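\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\title[Maximal subgroups of linear groups and division algebras]{A Margulis--Soifer theorem for arbitrary linear groups and division algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem*{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem*{remark}{Remark}
\newtheorem*{example}{Example}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\begin{abstract}
We prove that the multiplicative group of every noncommutative division algebra of finite dimension over its center has a maximal subgroup. This settles the existence problem studied by Hazrat and Wadsworth. The reason is a general one: every linear group that is not virtually solvable has a maximal subgroup of infinite index. Margulis and Soifer proved this for finitely generated groups, and Gelander and Glasner for countable nontorsion ones. We carry their ping-pong argument over to all cardinalities. It follows also that the Frattini subgroup of every linear group is solvable.
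\end{abstract}

\maketitle

\section{Introduction}

A proper subgroup $M$ of a group $\Gamma$ is \emph{maximal} if no subgroup lies strictly between $M$ and $\Gamma$, that is, if the action on $\Gamma/M$ is primitive. This action is faithful when $M$ has trivial core, and a group possessing such a maximal subgroup is called \emph{primitive}. In this note a \emph{linear group} is a subgroup of $\GL_n(K)$ for a commutative field $K$, and a \emph{division algebra} is always finite dimensional over its center. Groups are not assumed to be countable.

The multiplicative group of a field need not have any maximal subgroup, as $\C^*$ shows. The maximal subgroups of $D^*$, for a noncommutative division algebra $D$, have been studied since \cite{AMM,AM} (see the survey \cite{HMM}), but the question whether they always exist remained open. The strongest result is due to Hazrat and Wadsworth \cite{HW}. They show that if $D$ has center $F$ and $D^*$ has no maximal subgroup, then $\deg D$ is not a power of $2$, the group $F^{*2}$ is divisible, and for each odd prime $p$ dividing $\deg D$ there is a noncyclic division algebra of degree $p$ over $F$. Their work settles the degrees $2^m$ and $3^m$, and ties the general case to Albert's cyclicity problem.

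Maximal subgroups of linear groups have a separate history. Margulis and Soifer \cite{MS} proved that a finitely generated linear group has a maximal subgroup of infinite index unless it is virtually solvable. Gelander and Glasner \cite{GG1} extended this to countable nontorsion groups. They showed that those of \emph{almost simple type} (see Section \ref{sec:ast}) are primitive, and in \cite{GG2} that they have uncountably many faithful primitive actions. Continuum many maximal subgroups of $\SL_n(\Z)$ were constructed in \cite{GM}; see \cite{GGS} for a survey. For countable $D$ a positive answer to the question above can be read off from \cite{GG1}, although we have not seen this pointed out. However, maximal subgroups of small pieces of a group need not fit together, as the example of $\Q$ shows. Moreover, the ping-pong players of \cite{GG1} are chosen one at a time, each in the room left by finitely many others, while an uncountable group requires uncountably many players.

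Our main result, stated in Section \ref{sec:main}, is that every linear group $\Gamma$ of almost simple type is primitive, and has $2^{|\Gamma|}$ faithful primitive actions if it is not torsion. In particular, \emph{$D^*$ has $2^{|D|}$ maximal subgroups for every noncommutative division algebra $D$}. The new ingredient is to choose the players first and the absolute value afterwards. We show that an uncountable group of almost simple type contains $|\Gamma|$ independent generic elements. We then construct a single real valued absolute value for which all of them play ping-pong.

The strategy of applying Zorn's lemma above a dense free subgroup is that of \cite{MS,GG1}. The key device is taken from \cite{GG2}: a player $\eta$ may be replaced by either of $\eta c\eta$ and $\eta^2c\eta$, and a subgroup containing both must contain $c$. Choosing an absolute value in order to create proximal elements goes back to Tits \cite{Tits}.

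\section{Types of linear groups}

\subsection{Groups of almost simple type}\label{sec:ast}
We use the abstract form of the definition, given in \cite{GGS} for countable groups.

\begin{definition}
An infinite group is of \emph{almost simple type} if it has no nontrivial finite normal subgroup, and $[N,N']\ne 1$ for any two nontrivial normal subgroups $N,N'$.
\end{definition}

In such a group any two nontrivial normal subgroups intersect nontrivially, and no nontrivial normal subgroup is virtually solvable.

\begin{definition}
An \emph{envelope} of a group $\Gamma$ is a linear algebraic group $\G$ over an algebraically closed field, containing $\Gamma$ as a Zariski dense subgroup, such that $\G^0$ is nontrivial and semisimple and every nontrivial closed normal subgroup of $\G$ contains $\G^0$.
\end{definition}

A group with an envelope is of almost simple type, since the Zariski closure of each nontrivial normal subgroup contains the infinite nonabelian group $\G^0$.

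\begin{example}
For $K$ algebraically closed and $n\ge2$, the group $\PGL_n(K)$ is an envelope of each of its Zariski dense subgroups. This covers $\operatorname{SO}_3(\R)$ and, for odd $p$, the principal congruence subgroups of $\SL_2(\Z_p)$.
\end{example}

The next lemma is standard; compare \cite[Section 2]{GGS}.

\begin{lemma}\label{lem:env}
Every linear group $\Gamma$ has normal subgroups $\Lambda_1,\dots,\Lambda_s$, $s\ge0$, such that each $\Gamma/\Lambda_j$ has an envelope and $\bigcap_j\Lambda_j$ is virtually solvable. If $\Gamma$ is of almost simple type then it has an envelope.
\end{lemma}

\begin{proof}
Let $\G$ be the quotient of the Zariski closure of $\Gamma$ by its connected solvable radical. Write $\G^0=\HH_1\cdots\HH_s$, where each $\HH_j$ is the product of one $\G$-orbit of simple factors. Let $C_j$ be the centralizer of $\HH_j$ in $\G$, and let $\Lambda_j$ be the kernel of $\Gamma\to\G_j=\G/C_j$. The centralizer $\bigcap C_j$ of $\G^0$ is finite, so $\bigcap\Lambda_j$ is virtually solvable.

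The group $\G_j^0$ is the image of $\HH_j$, and its simple factors are permuted transitively. Hence it is contained in every closed normal subgroup of $\G_j$ of positive dimension. A finite normal subgroup centralizes $\G_j^0$. If $gC_j$ belongs to such a subgroup, then the connected group $[g,\HH_j]$ lies in the finite group $\HH_j\cap C_j$, so $g\in C_j$. Thus $\G_j$ is an envelope of $\Gamma/\Lambda_j$.

If $\Gamma$ is of almost simple type then $\bigcap\Lambda_j=1$, and therefore some $\Lambda_j$ is trivial.
\end{proof}

\begin{lemma}\label{lem:card}
If $\Gamma$ is linear of almost simple type and $1\neq N\lhd\Gamma$, then $|N|=|\Gamma|$.
\end{lemma}

\begin{proof}
The centralizer of $N$ is normal and commutes with $N$, so it is trivial. Centralizers are Zariski closed, hence some finite subset $\{n_1,\dots,n_s\}$ of $N$ already has trivial centralizer. Then $\gamma\mapsto(\gamma n_j\gamma^{-1})_j$ is an injection of $\Gamma$ into $N^s$, and $N$ is infinite.
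\end{proof}

\subsection{Multiplicative groups of division algebras}

\begin{lemma}\label{lem:div}
Let $D$ be a noncommutative division algebra with center $F$, and let $N$ be a noncentral subnormal subgroup of $D^*$. Then $\Gamma=NF^*/F^*$ is a nontorsion linear group of almost simple type, and $|\Gamma|=|D|$.
\end{lemma}

\begin{proof}
By Wedderburn's theorem $F$ is infinite, so $D$ is Zariski dense in $D\otimes_F\overline F\cong M_n(\overline F)$, where $n\geq 2$. Hence $D^*/F^*$ is Zariski dense in the simple group $\PGL_n(\overline F)$. By induction so is every term of a subnormal series from $D^*/F^*$ down to $\Gamma$. All these terms are therefore of almost simple type, and Lemma \ref{lem:card} gives $|\Gamma|=|D^*/F^*|=|D|$.

Suppose that $\Gamma$ is torsion. In characteristic zero it is then virtually abelian, by the Jordan--Schur theorem. In positive characteristic it is locally finite. The preimage in $D^*$ of a finite subgroup of $\Gamma$ is central-by-finite, so its commutator subgroup is finite. This commutator subgroup spans a finite division ring over the prime field, and is thus abelian. Hence $\Gamma$ is metabelian. Both conclusions are impossible for a group of almost simple type.
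\end{proof}

\subsection{Torsion groups}\label{sec:torsion}
This subsection is not needed for division algebras. We use the following facts about a torsion linear group, in which a Sylow $q$-subgroup means a maximal $q$-subgroup.
\begin{enumerate}
\item[(a)] The group is locally finite. For each prime $q$ its Sylow $q$-subgroups are conjugate. If $q$ is not the characteristic, they satisfy the descending chain condition on subgroups \cite[Chapters 2 and 9]{W}.
\item[(b)] If the group is locally solvable then it is solvable \cite[Chapter 3]{W}. So if it is not solvable, it has a finite nonsolvable subgroup. By \cite{Thompson} it then contains an element of order $2$ and an element of order $3$ or $5$.
\item[(c)] If the group is infinite and simple, then it is of Lie type over a locally finite field (Belyaev, Borovik, Hartley--Shute \cite{HS}, Thomas \cite{Thomas}). By the Bruhat decomposition it is then generated by finitely many elements together with the normalizer of a nontrivial proper Sylow $p$-subgroup, where $p$ is the characteristic of that field.
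\end{enumerate}

\begin{lemma}\label{lem:torsion}
A torsion linear group $\Gamma$ of almost simple type has a smallest nontrivial normal subgroup $S$. It is a direct product of finitely many isomorphic infinite simple groups.
\end{lemma}

\begin{proof}
We claim that a nontrivial torsion linear group with no nontrivial solvable normal subgroup has a minimal normal subgroup. By Zorn's lemma it suffices to show that a chain of nontrivial normal subgroups has nontrivial intersection. Call this intersection $N_0$. For each $q\in\{2,3,5\}$ other than the characteristic, fix a Sylow $q$-subgroup $Q_q$. By (a), some member $N$ of the chain satisfies $N\cap Q_q=N_0\cap Q_q$ for all these $q$. By (b), $N$ has an element of order $q$ for one of them, and by (a) this element has a conjugate in $Q_q$. So $N_0\ne1$.

Let $S$ be a minimal normal subgroup of $\Gamma$. It meets every nontrivial normal subgroup nontrivially, so it is contained in all of them. The product of the solvable normal subgroups of $S$ is solvable by (b), and it is normal in $\Gamma$, so it is trivial. Hence $S$ has a minimal normal subgroup $S_1$, which is nonabelian. The distinct $\Gamma$-conjugates of $S_1$ commute with each other and generate $S$. Therefore $S_1$ is simple and $S$ is the direct product of these conjugates. Their number is finite by the descending chain condition on centralizers, and they are infinite because $S$ is.
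\end{proof}

\subsection{The countable case, from \cite{GG1,GG2}}\label{sec:countable}
We shall quote the following theorem, in the formulation given in the introduction of \cite{GGS}.

\medskip
\noindent\emph{A countable nontorsion linear group of almost simple type admits uncountably many nonisomorphic faithful primitive actions.}

\section{The main theorem}\label{sec:main}

\begin{definition}
A subgroup $\Delta\le\Gamma$ is \emph{prodense} if $\Delta N=\Gamma$ whenever $1\ne N\lhd\Gamma$. It is \emph{cofinitely generated} if $\Gamma$ is generated by $\Delta$ and finitely many elements. The \emph{Frattini subgroup} $\Phi(\Gamma)$ is the intersection of the maximal subgroups of $\Gamma$, or $\Gamma$ itself if there are none.
\end{definition}

A proper cofinitely generated subgroup $\Delta$ lies in a maximal subgroup $M$: apply Zorn's lemma to the overgroups of $\Delta$ that do not contain all of the extra generators. If $\Delta$ is also prodense, then $M$ has trivial core.

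\begin{theorem}
Let $\Gamma$ be a linear group of almost simple type, of any cardinality.
\begin{enumerate}
\item $\Gamma$ is primitive.
\item If $\Gamma$ is not torsion, it has exactly $2^{|\Gamma|}$ nonisomorphic faithful primitive actions.
\end{enumerate}
\end{theorem}

Together with Lemma \ref{lem:div} this gives the answer for division algebras.

\begin{corollary}\label{cor:div}
Let $D$ be a noncommutative division algebra with center $F$. Then $D^*$ has $2^{|D|}$ conjugacy classes of maximal subgroups of infinite index with core $F^*$. The same holds for every noncentral subnormal subgroup $N$ of $D^*$, with core $N\cap F^*$.
\end{corollary}

\begin{corollary}\label{cor:lin}
Let $\Gamma$ be any linear group.
\begin{enumerate}
\item If $\Gamma$ is not virtually solvable, it has a maximal subgroup of infinite index.
\item $\Phi(\Gamma)$ is solvable. In particular, a linear group without maximal subgroups is solvable.
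\end{enumerate}
\end{corollary}

\begin{proof}
Take $\Lambda_1,\dots,\Lambda_s$ as in Lemma \ref{lem:env}. By the Theorem each $\Lambda_j$ is the core of a maximal subgroup, whose index is infinite because $\Gamma/\Lambda_j$ is infinite. If $\Gamma$ is not virtually solvable then $s\geq1$, which proves (1).

It follows also that $\Phi(\Gamma)\le\bigcap\Lambda_j$ is virtually solvable. Dividing $\Gamma$ by the largest solvable normal subgroup of $\Phi(\Gamma)$, we reduce (2) to the statement that a finite Frattini subgroup is nilpotent. Here the classical argument applies. If $P$ is a Sylow subgroup of $\Phi(\Gamma)$ then $\Gamma=\Phi(\Gamma)N_\Gamma(P)$. So $N_\Gamma(P)$ is cofinitely generated and lies in no maximal subgroup, which forces $P\lhd\Gamma$.
\end{proof}

\begin{remark}
For finitely generated linear groups $\Phi(\Gamma)$ is nilpotent, by a theorem of Platonov and Wehrfritz (see \cite{W}). This fails in general. For odd $p$, the Frattini subgroup of the abstract group $(1+p\Z_p)\ltimes\Z_p$ is $(1+p^2\Z_p)\ltimes p\Z_p$, whose center is trivial. The use of primitivity to bound Frattini subgroups follows \cite{GG1}.
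\end{remark}

\begin{remark}
An infinite primitive group that is not of almost simple type has two commuting transitive normal subgroups, and these must act regularly. This is the affine or diagonal situation of \cite{GG1,GG2}. So the Theorem removes both the countability and the nontorsion hypotheses from the classification of infinite primitive linear groups.
\end{remark}

\begin{proof}[Proof of the Theorem]
Put $\kappa=|\Gamma|$. Faithful primitive actions correspond to conjugacy classes of maximal subgroups with trivial core. There are at most $2^\kappa$ subgroups, and each has at most $\kappa$ conjugates. For (2) it is therefore enough to find $2^\kappa$ distinct maximal subgroups with trivial core. We first dispose of two special cases.

Suppose that $\Gamma$ is torsion, and let $S$ be as in Lemma \ref{lem:torsion}. Applying fact (c) of Section \ref{sec:torsion} to each simple factor, we find a Sylow $p$-subgroup $P$ of $S$ such that $1\ne P\ne S$ and $N_S(P)$ is cofinitely generated in $S$. Let $\Delta=N_\Gamma(P)$. It is a proper subgroup, by the minimality of $S$. The conjugacy of Sylow subgroups gives $\Delta S=\Gamma$. Hence $\Delta$ is prodense and cofinitely generated, and $\Gamma$ is primitive.

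Suppose next that $\Gamma$ is countable and not torsion. A proper subgroup $M$ is maximal with trivial core exactly when
\[
\forall g,h\ \big(g\in M\text{ or }h\in\langle M,g\rangle\big)\qquad\text{and}\qquad\forall g\ne1\ \exists h\ \big(hgh^{-1}\notin M\big).
\]
These subgroups thus form a Borel subset of $\{0,1\}^\Gamma$. It is uncountable by Section \ref{sec:countable}, so it has cardinality $2^{\aleph_0}$ by the perfect set theorem (compare \cite{Akh}).

\medskip
From now on $\kappa$ is uncountable. Let $I=\Gamma\times(\Gamma\setminus\{1\})$. For $i=(g,n)\in I$ put $g_i=g$, and let $N_i$ be the normal closure of $n$. We will construct
\begin{itemize}
\item elements $a,x_\infty\in\Gamma$,
\item elements $x_i\in N_i$ and integers $m_i\geq1$, for $i\in I$, and
\item indices $j(i)\in I$ with $N_{j(i)}=N_i$, for $i\in I$,
\end{itemize}
such that, with the notation
\[
\eta_i=ax_i^{m_i}a^{-1},\qquad c_i=x_{j(i)}\,g_i,
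\]
the following holds.
\begin{enumerate}
\item[$(*)$] For every function $\sigma:I\to\{1,2\}$, the elements $x_\infty$, $x_i$ and $\eta_i^{\sigma(i)}c_i\eta_i$ $(i\in I)$ form a basis of a free subgroup.
\end{enumerate}

Let us see why this suffices. Set
\[
\Delta_\sigma=\big\langle\, x_i,\ \eta_i^{\sigma(i)}c_i\eta_i\ :\ i\in I\,\big\rangle .
\]
This subgroup is proper, because it does not contain $x_\infty$. It is prodense, because $\eta_i^{\sigma(i)}c_i\eta_i\in g_iN_i$ for every $i$. The group $\langle\Delta_\sigma,a\rangle$ contains every $\eta_i$, hence every $c_i$, hence every $g_i$, so it equals $\Gamma$. Thus $\Delta_\sigma$ lies in a maximal subgroup $M_\sigma$ with trivial core, and $a\notin M_\sigma$.

Suppose that $M_\sigma=M_\tau$, while $\sigma(i)\ne\tau(i)$ for some $i$ with $g_i=a$. Then $M_\sigma$ contains both $\eta_ic_i\eta_i$ and $\eta_i^2c_i\eta_i$. It therefore contains $\eta_i$, then $c_i$, and finally $a=x_{j(i)}^{-1}c_i$, a contradiction. There are $\kappa$ indices with $g_i=a$, so we obtain $2^\kappa$ distinct subgroups $M_\sigma$.

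\medskip
We now fix the notation for the construction. Let $\G$ be an envelope of $\Gamma$ over an algebraically closed field $K$, and let $d=\dim\G$. Choose a maximal torus $\T\le\G^0$, a system of positive roots, and a cocharacter $\lambda$ with $\langle\alpha,\lambda\rangle>0$ for all positive roots $\alpha$. Let $U^{\pm}$ be the unipotent radicals of the two corresponding opposite Borel subgroups, and let $r=\dim U^+$. The whole group $\G$ acts on
\[
V=\textstyle\bigwedge^r\Lie(\G).
\]
Fix a basis of $V$ made of wedge products of $\T$-weight vectors. It contains distinct vectors $v_\pm$ spanning the lines $\bigwedge^r\Lie(U^\pm)$, with weights $\chi_\pm$. Among the basis vectors, $v_+$ is the only one whose weight has the largest pairing with $\lambda$, and $v_-$ is the only one whose weight has the smallest. Let $\varphi_\pm$ be the coordinate functionals of $v_\pm$, and let $E_\pm$ be the rank one idempotents $v\mapsto\varphi_\pm(v)v_\pm$. Define
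\[
W=\{c\in\G:\ \varphi_\eps(cv_\delta)\ne0\text{ and }\varphi_\eps(c^{-1}v_\delta)\ne0\text{ for all }\eps,\delta\in\{\pm\}\}.
\]
Since the Borel subgroups of $\G^0$ are conjugate, every component of $\G$ contains an element conjugating $U^\delta$ to $U^\eps$. So none of the functions defining $W$ vanishes identically on a component, and \emph{$W$ is open and dense in every component of $\G$}.

Let $k\subset K$ be a countable algebraically closed field over which $\G$, $\T$ and the representation on $V$, with its basis, are defined. Consider a family of points of irreducible $k$-varieties, with coordinates in some extension of $k$. We call it \emph{independent} if every finite subfamily is a generic point over $k$ of the product of the corresponding varieties. The field generated by an independent family is the direct limit of the function fields of these products. In particular it depends only on the varieties.

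\subsubsection*{First step}
There is an independent family of points $a$, $x_\infty$, $x_i$ $(i\in I)$ of $\G^0$, with $a,x_\infty\in\Gamma$ and $x_i\in N_i$.

Choose these points by a recursion of length $\kappa$. At each stage the earlier points generate over $k$ a field of cardinality less than $\kappa$. So it is enough to prove the following lemma. Its proof adapts the familiar argument that irreducible subsets through the identity generate a closed connected subgroup.

\begin{lemma}\label{lem:generic}
Let $1\ne N\lhd\Gamma$, and let $k\subset k'\subset K$ be a field with $|k'|<\kappa$. Then $N$ contains a generic point of $\G^0$ over $k'$.
\end{lemma}

\begin{proof}
Put $\mu=|k'|$. Call an irreducible closed subset $X\subset\G$ \emph{thick} if $X\cap N$ cannot be covered by $\mu$ proper closed subsets of $X$. Here closed sets may be defined over $K$. At most $\mu$ closed subsets are defined over $k'$, so it suffices to show that $\G^0$ is thick.

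Thickness is preserved by inversion, by translation by $N$, and by conjugation by $\Gamma$. By Lemma \ref{lem:card} we have $|N|>\mu$. So there is a closed set $X$ that is minimal subject to $|X\cap N|>\mu$. It is irreducible, thick and of positive dimension. After a translation it contains $1$.

If $X$ and $Y$ are thick, then so is the irreducible set $Z=\overline{XY}$. Indeed, let $Z_\beta$ $(\beta<\mu)$ be proper closed subsets of $Z$. The sets $\{x\in X:xY\subset Z_\beta\}$ are proper and closed in $X$, so some $x\in X\cap N$ avoids all of them. The sets $\{y\in Y:xy\in Z_\beta\}$ are then proper and closed in $Y$, so some $y\in Y\cap N$ avoids all of them. Now $xy\in Z\cap N$ lies in no $Z_\beta$.

Let $H$ have maximal dimension among the thick sets containing $1$. For every thick $Y\ni1$ we get $\overline{HY}=H$. Taking for $Y$ the sets $H$, $H^{-1}$ and $\gamma H\gamma^{-1}$ with $\gamma\in\Gamma$, we see that $H$ is a closed connected subgroup normalized by $\Gamma$, and hence by $\G$. As $H\ne1$ and $\G$ is an envelope, $H=\G^0$.
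\end{proof}

\subsubsection*{Second step}
There are an algebraically closed field $\Omega\supset K$, a nonarchimedean absolute value $|\cdot|:\Omega\to\R_{\ge0}$, and points $u_i\in\G^0(\Omega)$, $t_i\in\T(\Omega)$ for $i\in I\cup\{\infty\}$, such that
\begin{enumerate}
\item[(i)] $x_i=u_it_iu_i^{-1}$;
\item[(ii)] the family consisting of $a$ and all the $u_i$ is independent, and $|\cdot|$ is trivial on the field $L_0$ that it generates over $k$;
\item[(iii)] $|\chi(t_i)|=2^{\langle\chi,\lambda\rangle}$ for every character $\chi$ of $\T$.
\end{enumerate}

Let $L$ be an abstract field generated over $k$ by an independent family of points $a',u_i\in\G^0$ and $t_i\in\T$. The map $\G^0\times\T\to\G^0$, $(u,t)\mapsto utu^{-1}$, is dominant. Hence $a'$ and the points $u_it_iu_i^{-1}$ form an independent family. The subfield of $L$ that they generate is therefore $k$-isomorphic to a subfield of $K$, by a map sending $a'$ to $a$ and $u_it_iu_i^{-1}$ to $x_i$. Form the tensor product of $L$ and $K$ over this common subfield, divide by a maximal ideal, and let $\Omega$ be an algebraic closure of the result. In $\Omega$ we have $a'=a$, and (i) holds.

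Fix a basis $(\chi_s)$ of the character group of $\T$. The elements $\chi_s(t_i)$ are algebraically independent over $L_0$ and generate $L$ over it. Assign to $\chi_s(t_i)$ the value $2^{\langle\chi_s,\lambda\rangle}$, and extend multiplicatively to monomials. Assign to a nonzero polynomial over $L_0$ the largest value of a monomial occurring in it. By Gauss's lemma this defines an absolute value on $L$ satisfying (ii) and (iii). It extends to a real valued absolute value on $\Omega$: use the Gauss norm along a transcendence basis, and then extend along the remaining algebraic extension.

\subsubsection*{Third step}
We set up the ping-pong table. Let $\mathcal O\subset\Omega$ be the valuation ring and $\mathfrak m$ its maximal ideal. By (ii), $L_0$ lies in $\mathcal O$ and embeds in $\mathcal O/\mathfrak m$. Call the elements $u_i$ and $au_i$ of $\G^0(L_0)$ \emph{frames}. If $w\ne w'$ are frames, then $w^{-1}w'$ has the form $u_i^{-1}u_j$ with $i\neq j$, or the form $u_i^{-1}a^{\pm1}u_j$. In either case it is generic over $k$, so
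\begin{equation}\label{eq:frames}
w^{-1}w'\in W .
\end{equation}

Say that $\theta\in\Gamma$ is \emph{adapted} to the frame $w$ if, for both signs $\eps$, some scalar multiple of the matrix of $w^{-1}\theta^{\eps}w$ on $V\otimes\Omega$ has entries in $\mathcal O$ and is congruent to $E_\eps$ modulo $\mathfrak m$. Here $\theta^{\pm}$ stands for $\theta^{\pm1}$. By (iii), the matrix of $\chi_\eps(t_i)^{-\eps}\,t_i^{\eps}$ is diagonal, its entry at $v_\eps$ is $1$, and its other entries have absolute value less than $1$. Hence $x_i$ is adapted to $u_i$, and
\begin{equation}\label{eq:limit}
\chi_\eps(t_i)^{-\eps m}\,t_i^{\eps m}\longrightarrow E_\eps\qquad\text{as }m\to\infty .
\end{equation}

\begin{lemma}\label{lem:pp}
A family of elements adapted to pairwise distinct frames is a basis of a free subgroup.
\end{lemma}

\begin{proof}
Consider a word $\theta_1^{n_1}\cdots\theta_l^{n_l}$ with $l\geq1$, where $\theta_s$ is adapted to $w_s$, $w_s\ne w_{s+1}$, and $n_s\ne0$ has sign $\eps_s$. Some scalar multiple of its matrix has entries in $\mathcal O$ and is congruent modulo $\mathfrak m$ to $\prod_s w_sE_{\eps_s}w_s^{-1}$. This product is the map
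\[
v\longmapsto\Big(\prod_{s<l}\varphi_{\eps_s}\big(w_s^{-1}w_{s+1}v_{\eps_{s+1}}\big)\Big)\,\varphi_{\eps_l}(w_l^{-1}v)\;w_1v_{\eps_1}.
\]
By \eqref{eq:frames} it has rank one. Its entries lie in $L_0$, so it still has rank one modulo $\mathfrak m$. Since $\dim V\ge2$, the matrix of the word is not scalar.
\end{proof}

\subsubsection*{Fourth step}
For every $i\in I$ we can choose $j(i)$ and $m_i$ so that both $\eta_ic_i\eta_i$ and $\eta_i^2c_i\eta_i$ are adapted to the frame $w=au_i$.

Since $W$ is dense in every component, the set
\[
X=\{x\in\G^0(\Omega):\ w^{-1}xg_iw\notin W\}
\]
is proper and closed in $\G^0(\Omega)$. It is defined over an extension of $k$ of finite transcendence degree, say $e$. Any $e+1$ points of $X$ generate over $k$ a field of transcendence degree at most
\[
e+(e+1)(d-1)<(e+1)d .
\]
So $X$ contains at most $e$ of the independent points $x_j$. There are infinitely many $j\in I$ with $N_j=N_i$, and we let $j(i)$ be one of them with $x_{j(i)}\notin X$. Then $b=w^{-1}c_iw$ lies in $W$.

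Let $\eta=ax_i^ma^{-1}=wt_i^mw^{-1}$ and $\nu\in\{1,2\}$. Then $w^{-1}(\eta^\nu c_i\eta)w=t_i^{\nu m}\,b\,t_i^m$. By \eqref{eq:limit}, as $m\to\infty$, suitable scalar multiples of this matrix and of its inverse converge to
\[
E_+bE_+=\varphi_+(bv_+)E_+\qquad\text{and}\qquad E_-b^{-1}E_-=\varphi_-(b^{-1}v_-)E_-
\]
respectively. Both coefficients are nonzero because $b\in W$. After dividing by them, the errors have entries of absolute value less than $1$ for all large $m$. So $\eta^\nu c_i\eta$ is adapted to $w$ for all large $m$, and we take for $m_i$ a value that works for both $\nu=1$ and $\nu=2$.

Now, for any $\sigma$, the elements listed in $(*)$ are adapted to the pairwise distinct frames $u_\infty$, $u_i$ and $au_i$ $(i\in I)$. Lemma \ref{lem:pp} gives $(*)$, and the Theorem follows.
\end{proof}

\end{document}
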